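\documentclass[12pt]{article}
\title{\Large The First Laver Table with Period 32}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amssymb}

\newcommand{\qed}{\hfill$\square$}
\newcommand{\pf}{\noindent{\bf Proof.}\ }
\newcommand{\crit}{\mathrm{cr}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\tow}{\mathrm{tow}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\T}{\mathsf{T}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}

\begin{document}
\maketitle

\noindent{\small{\bf Abstract.}
Large cardinals imply that the first row of some Laver table has period 32. We show that the index of the first such table exceeds the running time of every Turing machine which $\ZFC$ proves to halt in at most $2\uparrow\uparrow1000$ symbols. Consequently, $\ZFC$ has no proof of that length that the period ever exceeds 16. The proof adapts Carlson's analysis of patterns of resemblance, by translations and incompressible sets, to a single finite table.}

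\bigskip

The {\it Laver table} $A_n$ is the set $\{1,\ldots,2^n\}$ with the unique operation satisfying
$$a*1\equiv a+1 \pmod{2^n},\qquad a*(b*c)=(a*b)*(a*c).$$
Its first row $1*1,1*2,\ldots$ is periodic. For $n=0,\ldots,9$ the periods are
$$1,\ 1,\ 2,\ 4,\ 4,\ 8,\ 8,\ 8,\ 8,\ 16,$$
and the period is 16 in every later table that has been computed. Using a theorem of Steel, Laver \cite{La} proved that the periods are unbounded if there is a nontrivial elementary embedding $V_\lambda\to V_\lambda$. Under that hypothesis there is a least $n$ for which the period is 32. Call it $Q$. We are concerned with two questions: how large is $Q$, and can one see that it exists without large cardinals?

Dougherty \cite{Do} proved $Q>F_9(F_8(F_8(254)))$, where $F_k$ is the $k^{\rm th}$ level of the Ackermann hierarchy. (The number he calls $F(4)$ is $Q-1$.) Qi \cite{Qi} has recently shown that $Q$ exceeds Graham's number, and has given a further bound in terms of a recursion on finite patterns. The statement that the periods are unbounded is unprovable in primitive recursive arithmetic \cite{DJ} and in Peano arithmetic \cite{Qi}. Asymptotic results of this kind do not bear on the single value $Q$. Indeed, if $Q$ exists then a computation proves that it does, so the second question has to be understood as a question about lengths of proofs.

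Let $\tow(0)=1$ and $\tow(k+1)=2^{\tow(k)}$.

\medskip

\noindent{\bf Main Theorem.} {\it Assume $Q$ exists.
\begin{enumerate}
\item If $\ZFC$ proves in at most $\tow(1000)$ symbols that a given Turing machine halts, then the machine halts in fewer than $Q$ steps.
\item Every proof in $\ZFC$ that $Q$ exists has more than $\tow(1000)$ symbols.
\end{enumerate}}

For example, $Q>{\rm TREE}(3)$, since the search for that number terminates by Kruskal's theorem. We do not determine the weakest large cardinal hypothesis which gives a short proof that $Q$ exists.

The method comes from Carlson's study \cite{Ca} of the structure ${\cal R}_2$. There, elementarity is handled through copies of finite configurations of ordinals. A structural lemma allows what lies above a suitable cut to be translated, so that configurations recur. Bounds are then obtained from {\it incompressible} configurations, those which have no lower copy. We use no theorem of \cite{Ca}, but we follow this plan with the critical points of $A_Q$ in place of the ordinals.

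Our {\it Main Structural Lemma} concerns a relation $\lhd$ which plays the part of Carlson's $\leq_1$. It says that links coming from below a cut survive when the part above the cut is translated.

The {\it Recurrence Theorem for Fans} finds, inside $A_Q$, a very long sequence of translations with a common cut. The {\it Recurrence Theorem for Frames} uses them to move a certain configuration, called a frame, while keeping all of its links.

The {\it Incompressibility Theorem} says that a finite system of recursion equations has an approximate solution which is invariant under the embedding of some frame. The solution is a configuration of least height. If it contained an error, a translation would correct the error and lower the height.

For the equations which define truth in a ramified hierarchy, an invariant solution yields a model of $\ZF$. The approximate solutions are good enough to show that $\ZFC$ has no short proof of a false halting statement. The Main Theorem follows by Berry's paradox.

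Several other ideas are borrowed. The action of a table on its critical points is that of Dougherty and Jech \cite{DJ}. Fans and Lemma \ref{ldouble} are Dougherty's \cite{Do}. The use of shift invariant kernels of directed graphs as a source of logical strength is Friedman's \cite{Fr10}, as is the idea of showing that a single finite instance of a theorem has only enormous proofs (see \cite{Sm}). The way we revise a play is modelled on the substitution method of Hilbert and Ackermann \cite{Ac}.

Section \ref{sp} lists the results we quote, and Section \ref{sb} describes the action on critical points.

Section \ref{sm} proves the Main Structural Lemma.

Sections \ref{sfan} and \ref{sframe} prove the two recurrence theorems.

Section \ref{sc} sets up the recursion equations, and Section \ref{si} solves them approximately.

Section \ref{sz} interprets $\ZF$, and Section \ref{sl} completes the proof.

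\section{Preliminaries}\label{sp}

The following facts are proved without large cardinals in Section 3 of \cite{DJ}.
\begin{itemize}
\item[(L1)] In $A_n$, $2^n*b=b$ and $a*2^n=2^n$.
\item[(L2)] Reduction modulo $2^n$ is a homomorphism of $A_{n+1}$ onto $A_n$.
\item[(L3)] The row $a*1,a*2,\ldots$ of $A_n$ is periodic, and its period is a power of 2. If $a<2^n$, the row increases strictly from $a+1$ to $2^n$ within each period.
\item[(L4)] The period of a row of $A_{n+1}$ is either equal to or twice the period of its image in $A_n$.
\end{itemize}
We write $\pi_n(a)$ for the period in $A_n$ of the row of the residue of $a$. We also use the values of $\pi_n(1)$ for $n\leq9$ listed above, and the entry $11*2=16$ of $A_4$ (see \cite{De}).

Proofs are written over a finite alphabet in any of the usual calculi, and the {\it length} of a proof is its number of symbols. Turing machines start on an empty tape. Three results from logic are needed.
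\begin{itemize}
\item (G\"odel) Relativization to $L$ turns a proof in $\ZFC$ of an arithmetical sentence into a proof in $\ZF$.
\item (Matiyasevich \cite{Ma}) There are polynomials $p,q$ with natural number coefficients such that, provably in $\ZF$, machine number $e$ halts iff $p(e,\vec x)=q(e,\vec x)$ has a solution in natural numbers.
\item (Herbrand, Gentzen; see \cite{Bu}) Assume $U$ is a set of universal sentences in a language with a constant, $\theta$ is quantifier free, and $U\cup\{\forall x\exists y\,\theta(x,y)\}$ has a refutation of length at most $s$, where $s\geq100$. There are $n\leq\tow(2^s)$ and terms $\tau_0,\ldots,\tau_{n-1}$, the variables of $\tau_d$ being among $y_0,\ldots,y_{d-1}$, such that $U\cup\{\theta(\tau_d,y_d):d<n\}$ is unsatisfiable.
\end{itemize}
The last bound is a weak form of the usual bound for cut elimination.

\section{Basic Lemmas}\label{sb}

From here on we assume that $Q$ exists, and we work in $A=A_Q$. Let $\Gamma=\{0,\ldots,Q-1\}$. The symbol $\infty$ is larger than every integer.

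\begin{dfn}
For $m\in\Gamma$, $a\equiv_mb$ means $a\equiv b\pmod{2^m}$, and $a\equiv_\infty b$ means $a=b$. The {\bf critical point} $\crit(a)$ is the largest $m\in\Gamma\cup\{\infty\}$ with $a\equiv_m2^Q$. Each $a\in A$ acts on $\Gamma\cup\{\infty\}$ by
$$a(m)=\crit(a*2^m)\quad(m\in\Gamma),\qquad a(\infty)=\infty.$$
\end{dfn}

By (L2), each $\equiv_m$ is a congruence.

\begin{lem}\label{lbasic}
Assume $a,b,c\in A$ and $m,n\in\Gamma\cup\{\infty\}$.
\begin{enumerate}
\item $a(m)\geq m$. If $m<n$ then $a(m)<a(n)$ or $a(m)=a(n)=\infty$.
\item If $b\equiv_mc$ then $a*b\equiv_{a(m)}a*c$.
\item $\crit(a*b)=a(\crit(b))$ and $(a*b)(a(m))=a(b(m))$.
\item If $a\equiv_nb$ and $a(m)<n$ then $b(m)=a(m)$.
\item $a*b\equiv_{\crit(a)}b$, and $a(m)=m$ for $m<\crit(a)$. If $m=\crit(a)<\infty$ then $a(m)>m$.
\end{enumerate}
\end{lem}
\pf
For $n\leq Q$, (L2) and (L3) show that $a*b$ and $a*c$ are congruent modulo $2^n$ iff $\pi_n(a)$ divides $b-c$. Taking $b=2^m$ and $c=2^Q$, we obtain for $m\in\Gamma$
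$$(\dagger)\qquad\qquad a(m)\geq n\quad\text{iff}\quad\pi_n(a)\leq2^m.$$
Part 1 follows from $(\dagger)$ and (L4). The same observation shows that if $m$ is largest with $b\equiv_mc$, then $a(m)$ is largest with $a*b\equiv_{a(m)}a*c$. This gives part 2 and, with $c=2^Q$, the first equation of part 3. For the second equation, take critical points in $(a*b)*(a*2^m)=a*(b*2^m)$.

Part 4 holds because $a*2^m\equiv_nb*2^m$. The first two assertions of part 5 follow from (L1) and part 4. If $m=\crit(a)<\infty$, the image of $a$ in $A_{m+1}$ is $2^m$. Its period is at most $2^m$ by (L3), so $a(m)>m$ by $(\dagger)$.
\qed

\medskip

This lemma will be used constantly, usually without mention.

\section{The Main Structural Lemma}\label{sm}

\begin{dfn}
A {\bf block} is an element $b\in A$ with $\crit(b)=0$ and $b(b(0))<\infty$. Its {\bf location} is $|b|=b(0)$.

Assume $b$ and $c$ are blocks and $z=|b|$. An element $f\in A$ is a {\bf link} from $b$ to $c$ if
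\begin{enumerate}
\item $\crit(f)=z$ and $b(z)\leq|c|$,
\item $f(|c|)\leq c(z)$,
\item $f*b\equiv_\zeta c$, where $\zeta=(f*b)(z)$.
\end{enumerate}
We write $b\lhd c$ if there is such a link.
\end{dfn}

In this situation $0<z<b(z)\leq|c|$, and
\begin{equation}\label{elink}
f(z)<\zeta<f(b(z))\leq f(|c|)\leq c(z)<c(|c|)<\infty,
\end{equation}
since the first three terms are the values of $f*b$ at $0$, $z$ and $f(z)$. In particular $|c|=(f*b)(0)=f(z)$. Thus a link moves $[|b|,|c|]$ into $[|c|,c(|b|)]$, and the room it needs is governed by the location of $b$.

If $\crit(g)>0$ and $g(c(|c|))<\infty$, then $g*f$ is a link from $g*b$ to $g*c$ whenever $f$ is a link from $b$ to $c$. This follows from parts 1--3 of Lemma \ref{lbasic}. We refer to it as {\it invariance}.

\medskip

\noindent{\bf Main Structural Lemma.} {\it Assume $b\lhd c$.
\begin{enumerate}
\item If $\crit(g)\geq|c|$ and $g(c(|c|))<\infty$ then $b\lhd g*c$.
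\item If $c'$ is a block, $c'\equiv_nc$ and $c(|b|)<n$ then $b\lhd c'$.
\item If $b'\equiv_{|c|}b$ and $b(|b|)<|c|$ then $b'$ is a block, $|b'|=|b|$ and $b'\lhd c$.
\end{enumerate}}
\pf
Let $f$ be a link from $b$ to $c$, and let $z$ and $\zeta$ be as in the definition.

For part 1, let $f'=g*f$. By invariance $f'$ is a link from $g*b$ to $g*c$, and $|g*b|=g(z)=z$. So $f'$ satisfies the first two conditions for being a link from $b$ to $g*c$. Let $n=f'(|c|)$, which is at most $f'(|g*c|)<\infty$. Since $g*b\equiv_{|c|}b$, we have $f'*b\equiv_nf'*(g*b)$. Moreover,
$$(f'*b)(z)<(f'*b)(f'(z))=f'(b(z))\leq n.$$
Hence $f'*b$ and $f'*(g*b)$ have the same value $\zeta'$ at $z$, and $f'*b\equiv_{\zeta'}f'*(g*b)\equiv_{\zeta'}g*c$.

For part 2, $c'$ agrees with $c$ at $0$ and $z$, and $\zeta<n$ by (\ref{elink}). So $f$ is a link from $b$ to $c'$.

For part 3, $\crit(b')=0$ and $b'$ agrees with $b$ at $0$ and $z$. Also $f*b'\equiv_{f(|c|)}f*b$ and $\zeta<f(|c|)$. So $f$ is a link from $b'$ to $c$.
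\qed

\begin{cor}\label{clink}
Assume $g$ is a link from $c$ to $d$.
\begin{enumerate}
\item $g*c$ is a block with location $|d|$, and $g(|d|)<d(|d|)$.
\item If $b$ is a block and $|b|<|c|$, then $b\lhd d$ iff $b\lhd g*c$.
\item If $b\lhd c$ then $b\lhd d$. Thus $\lhd$ is transitive.
\end{enumerate}
\end{cor}
\pf
Part 1 follows from (\ref{elink}). For part 2, let $n=(g*c)(|c|)$. Then $g*c\equiv_nd$ and $(g*c)(|b|)<n$, so $d(|b|)<n$ as well. Apply part 2 of the Main Structural Lemma in each direction. For part 3, $b\lhd g*c$ by part 1 of that lemma, and therefore $b\lhd d$.
\qed

\section{The Recurrence Theorem for Fans}\label{sfan}

Let $j$ be the element 1 of $A$, and put $j_1=j$ and $j_{i+1}=j_i*j$. By $(\dagger)$ and the known periods,
$$j(0)=1,\quad j(1)=2,\quad j(2)=4,\quad j(3)=8.$$
Let $F=j(4)$. Since $\pi_Q(1)=32$, we have $F<\infty$. This inequality is all that we use of the choice of $Q$.

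\begin{dfn}
Assume $c,s,t\in\Gamma$ and $s\leq t$. A {\bf fan} from $c$ in $[s,t]$ of length $m$ is a sequence $e_0,\ldots,e_{m-1}$ of elements with critical point $c$ such that, with $t_i=e_i(c)$,
$$s\leq t_0<e_0(t_0)\leq t_1<e_1(t_1)\leq\cdots\leq t_{m-1}<e_{m-1}(t_{m-1})\leq t.$$
\end{dfn}

If $g(t)<\infty$, the elements $g*e_i$ form a fan from $g(c)$ in $[g(s),g(t)]$, the {\it image} of the fan under $g$. Fans from $c$ in adjacent intervals can be concatenated.

Let $C(0)=1$ and $C(m+1)=C(m)+2^{C(m)}$. Then $C(1)=3$, $C(3)=2059$ and $C(m)\geq\tow(m)$. The next lemma is a form of Lemmas 2--4 of \cite{Do}.

\begin{lem}\label{ldouble}\
\begin{enumerate}
\item If there is a fan from 1 in $[2,t]$ of length $m$, there is a fan from 0 in $[1,t]$ of length $2^m$.
\item If there is a fan from 2 in $[4,t]$ of length $m$, there is a fan from 1 in $[2,t]$ of length $C(m)$.
\end{enumerate}
\end{lem}
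\pf
Both parts are proved by induction on $m$. For $m=0$ take $j$ and $j_2$ respectively.

For part 1, let $e$ be the last member of a fan of length $m+1$, and let $s=e(1)$. The earlier members give a fan from 0 in $[1,s]$ of length $2^m$. Its image under $e$ is a fan from 0 in $[s,t]$. Concatenate the two.

For part 2, let $e$ again be the last member, and let $s=e(2)$. The earlier members give a fan from 1 in $[2,s]$ of length $C(m)$. By part 1 there is a fan from 0 in $[1,s]$ of length $2^{C(m)}$. The element $e*j$ sends $0,1,s$ to $1,s,e(4)$, and $e(4)\leq t$. So the image of the second fan under $e*j$ is a fan from 1 in $[s,t]$. Append it to the first.
\qed

\medskip

Let $\Lambda=\tow(\tow(2059))$.

\begin{thm}\label{tfan}
{\bf (Recurrence Theorem for Fans)}
There are $e\in A$ and $s\geq8$ with $\crit(e)=3$, $e(3)=s$ and $e(s)<\infty$, and there is a fan from 2 in $[4,s]$ of length $\Lambda$.
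\end{thm}
\pf
Let $\lambda=j_7(1)$ and $\xi=j_7(2)$. Each line of the following table is obtained from the one before it by the rules $\crit(j_{i+1})=j_i(0)$ and $j_{i+1}(j_i(m))=j_i(j(m))$. The one exception is the value $j_3(1)=3$, which is forced by monotonicity.
$$\begin{array}{c|c|l}
&\crit&\text{values}\\ \hline
j_1&0&0\mapsto1,\ \ 1\mapsto2,\ \ 2\mapsto4,\ \ 4\mapsto F\\
j_2&1&1\mapsto2,\ \ 2\mapsto4,\ \ 4\mapsto F\\
j_3&0&0\mapsto2,\ \ 1\mapsto3,\ \ 2\mapsto4,\ \ 4\mapsto F\\
j_4&2&2\mapsto3,\ \ 3\mapsto4,\ \ 4\mapsto F\\
j_5&0&0\mapsto1,\ \ 1\mapsto3,\ \ 3\mapsto F\\
j_6&1&1\mapsto3\\
j_7&0&0\mapsto3,\ \ 3\mapsto j_6(2),\ \ j_6(2)\mapsto j_6(4)\\
j_8&3&3\mapsto\lambda,\ \ \lambda\mapsto\xi
\end{array}$$

{\bf Claim 1.} $4\leq\lambda<\xi$ and $j_7(\xi)<\infty$.

Let $a=j_5*j_3$. By distributivity $a=(j_6*j_6)*j_6$. Since $\crit(j_6*j_6)=3$,
$$a(2)=(j_6*j_6)(j_6(2))=j_6(j_6(2)).$$
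On the other hand $a(3)=a(j_5(1))=j_5(j_3(1))=F$. Hence $j_6(j_6(2))<F$. Since $j_6(2)\geq4$, it follows that $j_6(4)<\infty$. Now $3<\lambda<\xi<j_7(3)=j_6(2)$, and so $j_7(\xi)<j_6(4)$.

\medskip

{\bf Claim 2.} There is a fan from 2 in $[4,\xi]$ of length 1.

The element $j_8*j_4$ has critical point 2. It sends 2 to $j_8(3)=\lambda$, and it sends $\lambda$ to $j_8(j_4(3))=j_8(4)\leq\xi$.

\medskip

By Claim 2 and Lemma \ref{ldouble}, there is a fan from 1 in $[2,\xi]$ of length 3, and hence a fan $f_0,\ldots,f_7$ from 0 in $[1,\xi]$. In particular $\xi\geq8$ and $f_1(0)\geq2$. By Claim 1 its image under $j_7$ is a fan $e_0,\ldots,e_7$ from 3. Put $s_i=e_i(3)$. Then $s_1\geq j_7(2)=\xi\geq8$.

For $1\leq i\leq7$, the element $e_i*j$ has the values
\begin{equation}\label{erho}
0\mapsto1,\qquad1\mapsto2,\qquad2\mapsto e_i(4),\qquad s_i\mapsto e_i(8)\leq e_i(s_i).
\end{equation}
Suppose $1\leq i<7$ and there is a fan from 2 in $[4,s_i]$ of length $m$. Lemma \ref{ldouble} gives a fan from 1 in $[2,s_i]$ of length $C(m)$. By (\ref{erho}), its image under $e_i*j$ is a fan from 2 in $[4,s_{i+1}]$. Starting with Claim 2, six such steps give a fan from 2 in $[4,s_7]$ of length $C(C(C(C(2059))))\geq\Lambda$. Take $e=e_7$.
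\qed

\section{The Recurrence Theorem for Frames}\label{sframe}

\begin{dfn}
A {\bf frame} of length $m\geq1$ is a sequence $\Phi=(J,h,e_0,\ldots,e_{m-1})$ of elements of $A$ such that, with $\kappa_0=|h|$, $\kappa_1=J(\kappa_0)$ and $\kappa_2=J(\kappa_1)$,
\begin{enumerate}
\item $h$ and $J*h$ are blocks, $\crit(J)=\kappa_0$ and $h\lhd J*h$,
\item $e_0,\ldots,e_{m-1}$ is a fan from $\kappa_2$ in $[J(\kappa_2),t]$ for some $t\in\Gamma$.
\end{enumerate}
Put $h_1=J*h$, $h_2=J*h_1$ and $t_i=e_i(\kappa_2)$. The {\bf height} of $\Phi$ is $\hgt(\Phi)=e_{m-1}(t_{m-1})$. If $m\geq2$, $\Phi^-$ is the frame obtained by deleting $e_{m-1}$.
\end{dfn}

In a frame, $h_1(\kappa_1)=J(h(\kappa_0))\leq\kappa_2$ and $h_2(\kappa_2)\leq J(\kappa_2)\leq t_0$. So $h_1\lhd h_2$ by invariance, and these blocks have locations $\kappa_1$ and $\kappa_2$.

\begin{dfn}
A block $b$ is {\bf admissible} for $\Phi$ if $b\lhd h_2$ and, in case $|b|<\kappa_1$, also $b\lhd h_1$ and $b(|b|)<\kappa_1$. The location of an admissible block is an {\bf admissible point}.
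\end{dfn}

Admissibility does not depend on the fan. If $z<\kappa_1$ is admissible then so is $J(z)$: for $z<\kappa_0$ we have $J(z)=z$, and otherwise $J*b$ is admissible for any admissible $b$ at $z$.

Say that $g$ {\it applies} to $\Phi$ if $\crit(g)>0$ and $g(\hgt(\Phi))<\infty$. Multiplying each entry on the left by $g$ then gives a frame $g\Phi$ of height $g(\hgt(\Phi))$. If $b$ is admissible for $\Phi$, then $g*b$ is admissible for $g\Phi$.

\begin{lem}\label{lframe}
There is a frame of length $\Lambda$.
\end{lem}
\pf
Take $e$, $s$ and a fan as in Theorem \ref{tfan}. Let $\rho=e*j$, $J=\rho*j$ and $h=j$. By (\ref{erho}), $\rho(s)<\infty$, $\crit(J)=1$, and $J$ sends $1,2,\rho(2)$ to $2,\rho(2),\rho(4)$. So $\kappa_2=\rho(2)$, and the image of the fan under $\rho$ is a fan from $\kappa_2$ in $[J(\kappa_2),\rho(s)]$. Also $J*j$ is a block with location 2.

We check that $j_2$ is a link from $j$ to $J*j$. The first condition is clear. Since $\crit(e)=3$, we have $e\equiv8\pmod{16}$, and hence $J*j\equiv11\pmod{16}$. As $11*2=16$ in $A_4$, this gives $(J*j)(1)\geq4=j_2(2)$, which is the second condition. It also gives $J*j\equiv_3j_3$. This is the third condition, because $j_2*j=j_3$ and $j_3(1)=3$.
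\qed

\begin{thm}\label{tframe}
{\bf (Recurrence Theorem for Frames)}
Assume $\Phi$ is a frame of length $m\geq2$. Let $e=e_{m-1}$ and $t=t_{m-1}$, and put
$$l=e*h_2,\qquad G=e*J,\qquad H=G*J.$$
\begin{enumerate}
\item $l$ is a block, $|l|=t$ and $l(t)\leq\hgt(\Phi)$. If $b\lhd h_2$ then $b\lhd l$.
\item $\crit(G)=\kappa_0$, $G(t)\leq\hgt(\Phi)$, and $G(z)=J(z)$ for $z<\kappa_1$. If $b$ is admissible for $\Phi$ and $\kappa_0\leq|b|<\kappa_1$, then $G*b$ is admissible for $\Phi$.
\item $\crit(H)=\kappa_1$, $H(\kappa_1)=t$, $H$ applies to $\Phi^-$, and $\hgt(H\Phi^-)\leq\hgt(\Phi)$. Every $b\lhd h_2$ is admissible for $H\Phi^-$.
\end{enumerate}
\end{thm}
\pf
Since $h_2(\kappa_2)\leq t$, part 1 follows from part 1 of the Main Structural Lemma.

For part 2, $G(z)=e(J(z))$ whenever $z<\kappa_2$. So $G$ agrees with $J$ below $\kappa_1$, and $G(\kappa_1)=t$. Also $G(t)=e(J(\kappa_2))\leq e(t)$. If $b$ is as stated, then $J*b\lhd h_2$ and $(J*b)(|J*b|)=J(b(|b|))<\kappa_2$. Since $G*b\equiv_{\kappa_2}J*b$, part 3 of the Main Structural Lemma gives $G*b\lhd h_2$. The location of $G*b$ is at least $\kappa_1$, so it is admissible.

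For part 3, $\crit(H)=G(\kappa_0)=\kappa_1$, $H(\kappa_1)=G(\kappa_1)=t$ and $H(t)=G(\kappa_2)\leq\hgt(\Phi)$. As $\hgt(\Phi^-)\leq t$, the first sentence follows. Next, $e*h_1\equiv_{\kappa_2}h_1$ and $G*h\equiv_{\kappa_2}h_1$, so
$$l=G*(e*h_1)\ \equiv_{G(\kappa_2)}\ G*h_1=H*(G*h)\ \equiv_{H(\kappa_2)}\ H*h_1.$$
Since $H(\kappa_2)\leq H(t)=G(\kappa_2)$, we have $l\equiv_{H(\kappa_2)}H*h_1$. Now assume $b\lhd h_2$. Then $b\lhd l$, and
$$(H*h_1)(|b|)<(H*h_1)(t)=H(h_1(\kappa_1))\leq H(\kappa_2).$$
Hence $l(|b|)<H(\kappa_2)$, and part 2 of the Main Structural Lemma gives $b\lhd H*h_1$. By transitivity $b\lhd H*h_2$. Finally $b(|b|)\leq\kappa_2<t=H(\kappa_1)$.
\qed

\medskip

A {\it marked frame} is a frame together with admissible points
$$\kappa_0=c_0<c_1<\cdots<c_{10}<\kappa_1.$$
The marks of $g\Phi$ are the points $g(c_i)$.

\begin{cor}\label{cmarked}
There is a marked frame of length $\Lambda-10$.
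\end{cor}
\pf
Passing from $\Phi$ to $H\Phi^-$ leaves $\kappa_0$ unchanged. By part 3 of the theorem, the blocks $h$ and $h_1$ of $\Phi$, as well as all blocks admissible for $\Phi$, are admissible for $H\Phi^-$, and they are located below $H(\kappa_1)$. Do this ten times, starting with the frame of Lemma \ref{lframe}.
\qed

\section{Claims}\label{sc}

{\it Objects} are generated by a free pairing operation $\langle x,y\rangle$ from two disjoint kinds of atoms: a {\it numeral} for each natural number, and a {\it point} for each positive element of $\Gamma$. Longer tuples are associated to the left, so a tuple whose first entry is a numeral can be read in only one way. The {\it rank} $\rk(x)$ is the largest point occurring in $x$, or 0 if there is none. We write $x\preceq y$ and $x\prec y$ for $\rk(x)\leq\rk(y)$ and $\rk(x)<\rk(y)$. If $g(\rk(x))<\infty$, then $gx$ is the result of replacing each point $z$ in $x$ by $g(z)$.

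Let $R(\langle x,y\rangle)=y$, and let $R$ fix atoms. Extend $+$ and $\cdot$ from the numerals to all objects by treating other arguments as 0.

Let $\cal L$ be the relational language with symbols for $=$, $\preceq$, the graphs of pairing, $+$ and $\cdot$, and one more binary symbol $\in$, as yet uninterpreted. A formula is {\it bounded} if its quantifiers have the form $\exists v\preceq v'$ or $\forall v\preceq v'$.

\begin{dfn}
The {\bf $m$-formulas}, for $m\geq1$, are generated as follows.
\begin{enumerate}
\item If $\alpha$ is atomic with variables among $v_1,\ldots,v_m$, then $\neg\alpha$ is an $m$-formula of depth 1.
\item If $\psi$ and $\chi$ are $(m+1)$-formulas, $k$ is the larger of their depths and $i\leq m$, then $\neg\exists v_{m+1}\preceq v_i\,(\psi\vee\chi)$ is an $m$-formula of depth $k+1$.
\end{enumerate}
\end{dfn}

Since $\preceq$ is reflexive, vacuous quantifiers are harmless. So every bounded formula in $v_1,\ldots,v_m$ is equivalent to an $m$-formula. We identify formulas with numerals coding them.

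\begin{dfn}
A {\bf claim} is an object
$$[\varphi;d_0,\ldots,d_k;a_1,\ldots,a_m]=\langle\varphi,\langle0,d_0,\ldots,d_k\rangle,a_1,\ldots,a_m\rangle$$
where $\varphi$ is an $m$-formula of depth at most $k$ and $a_1,\ldots,a_m\prec d_0\prec\cdots\prec d_k$.

We write $x\to y$ if $x$ is such a claim and one of the following holds.
\begin{enumerate}
\item $\varphi$ is $\neg\exists v_{m+1}\preceq v_i\,(\psi_0\vee\psi_1)$, and $y=[\psi_\epsilon;d_0,\ldots,d_{k-1};a_1,\ldots,a_m,b]$ for some $\epsilon<2$ and $b\preceq a_i$.
\item $\varphi$ is $\neg\,v_i\in v_{i'}$, $y=\langle a_{i'},a_i\rangle$, and $y$ is a claim.
\item $\varphi$ is $\neg\alpha$ for an atomic $\alpha$ without $\in$, $\alpha(a_1,\ldots,a_m)$ is true, and $y=\langle0,d_0\rangle$.
\end{enumerate}
\end{dfn}

Think of $x\to y$ as saying that $y$, if correct, refutes $x$. The objects $d_i$ are there to make ranks decrease. The next section uses only two properties of this relation:
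\begin{itemize}
\item If $x\to y$ then $0<\rk(y)<\rk(x)$.
\item If $x\to y$ and $g(\rk(x))<\infty$ then $gx\to gy$.
\end{itemize}

\begin{dfn}
Assume $\Phi$ is a marked frame. $X_\Phi$ is the structure whose universe consists of the objects all of whose points are admissible for $\Phi$. It has the relations $\preceq$, $\to$ and ``is a claim'', constants for the numerals and for $c_0,\ldots,c_{10}$, and the operations of pairing, $R$, $+$, $\cdot$ and $\dot J$. Here $\dot Jx=Jx$ if $\rk(x)<\kappa_1$, and $\dot Jx=x$ otherwise.
\end{dfn}

The universe is closed under $\dot J$ by the remark following the definition of admissibility. If $g$ applies to $\Phi$, then $x\mapsto gx$ maps $X_\Phi$ into $X_{g\Phi}$ and commutes with all terms. For $\dot J$ this is part 3 of Lemma \ref{lbasic}.

\section{Incompressible Plays}\label{si}

In this section, fix $n$ with $3\cdot2^n\leq\Lambda-10$, and fix terms $\tau_0,\ldots,\tau_{n-1}$ in the language of the structures $X_\Phi$ such that the variables of $\tau_d$ are among $y_0,\ldots,y_{d-1}$.

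\begin{dfn}
A {\bf play} is a sequence $u=(\Phi,y_0,\ldots,y_{n-1})$, where $\Phi$ is a marked frame and $y_d\in X_\Phi$, such that for each $d$ the value $x_d=\tau_d(y_0,\ldots,y_{d-1})$ satisfies $y_d=x_d$ or $x_d\to y_d$. In the first case $d$ is {\bf accepted}, and in the second it is {\bf refuted}. The {\bf index} of $u$ is
$$\sigma(u)=\sum\{2^{n-1-d}:d\text{ is accepted}\}.$$
\end{dfn}

The length and height of a play, and admissibility for it, are those of its frame. Any initial part of a play can be completed by accepting the remaining moves.

\begin{dfn}
We define justified plays and sources together, by recursion on height.
\begin{enumerate}
\item A {\bf source} for an object $y$ is a triple $(v,d,b)$ such that $v$ is a justified play of length at least $3\sigma(v)+1$, move $d$ of $v$ is accepted and has value $y$, and $b$ is a block admissible for $v$ with $|b|=\rk(y)$.
\item A play $u$ is {\bf justified} if, for each refuted $d$, the object $y_d$ has a source $(v,d',b)$ such that $b$ is admissible for $u$ and $\hgt(v)$ is less than the point $\kappa_2$ of $u$.
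\end{enumerate}
A play $u$ is {\bf live} if it is justified and has length at least $3\sigma(u)+3$. It is {\bf incompressible} if it is live and no live play has smaller height.
\end{dfn}

A justified play remains justified when its fan is shortened. If $g$ applies to the frame of $u$, then $gu=(g\Phi,gy_0,\ldots,gy_{n-1})$ is a play with the same accepted moves. By induction on height, $gu$ is justified if $u$ is, and $(gu,d,g*b)$ is a source for $gy$ if $(u,d,b)$ is a source for $y$.

The play which accepts every move, on the frame of Corollary \ref{cmarked}, is live. Hence incompressible plays exist.

\begin{lem}\label{lrevise}
Assume $x\to y$, $(v,d,b)$ is a source for $x$, and $(v',d',b')$ is a source for $y$. Assume also that $\hgt(v')\leq|b|$, that $b'\lhd b$, and that every point of $y$ is the location of a block $a\lhd b$. There is a live play of height at most $\hgt(v)$.
\end{lem}
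\pf
Let $\Phi$ be the frame of $v$. Its length is at least 4, since $\sigma(v)\geq1$. Let $H$ be as in Theorem \ref{tframe}, and let $\Psi=H\Phi^-$. The symbols $\kappa_1$, $\kappa_2$ and $h_2$ refer to $\Phi$.

Suppose $a\lhd b$. Then $a\lhd h_2$ by transitivity. If $|a|<\kappa_1$, then $H(|a|)=|a|$, and $a$ is admissible for $\Psi$ by part 3 of Theorem \ref{tframe}. If $|a|\geq\kappa_1$, then $H*a\lhd H*h_2$ and $|H*a|\geq H(\kappa_1)$, so $H*a$ is admissible for $\Psi$.

It follows that $Hy\in X_\Psi$. It also follows that $Hy$ has a source whose block is admissible for $\Psi$: take $(v',d',b')$ if $\rk(y)<\kappa_1$, and $(Hv',d',H*b')$ otherwise. Since $\hgt(v')\leq|b|<\kappa_2$, the play of this source has height less than $H(\kappa_2)$.

Define a play $w$ with frame $\Psi$ as follows. Before move $d$, use the images under $H$ of the moves of $v$. The value of $\tau_d$ is then $Hx$. Refute it with $Hy$, and accept all later moves. The refuted moves before $d$ are justified by the images of their sources, and move $d$ is justified by the previous paragraph. The first move at which $v$ and $w$ differ in status is accepted in $v$ and refuted in $w$, so $\sigma(w)<\sigma(v)$. The length of $w$ is therefore at least $3\sigma(v)\geq3\sigma(w)+3$. Finally, $\hgt(\Psi)\leq\hgt(\Phi)$.
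\qed

\begin{thm}\label{tinc}
{\bf (Incompressibility Theorem)}
Assume $u=(\Phi,y_0,\ldots,y_{n-1})$ is incompressible, and let
$$K=\{y_d:d<n\}\cup\{\dot Jy_d:d<n\}.$$
There are no $x,y\in K$ with $x\to y$.
\end{thm}
\pf
Let $m\geq3\sigma(u)+3$ be the length of $\Phi$.

\medskip

{\bf Claim.} Every element of $K$ of positive rank has a source $(v,d,b)$ such that $\hgt(v)\leq t_{m-1}$ and $b$ is admissible for $\Phi$.

First consider $y_d$. If $d$ is accepted, let $v$ be $u$ with the last two members of its fan deleted, and let $b$ be any admissible block located at $\rk(y_d)$. If $d$ is refuted, use a source which justifies it. In either case we obtain a source $(v,d',b)$ for $y_d$ with $\hgt(v)\leq t_{m-2}$ and $b$ admissible for $\Phi$.

Now suppose $\dot Jy_d\neq y_d$, so that $\kappa_0\leq|b|<\kappa_1$. Let $G=e_{m-2}*J$. By part 2 of Theorem \ref{tframe}, applied to $\Phi^-$, we have $Gy_d=\dot Jy_d$ and $G(t_{m-2})\leq t_{m-1}$, and $G*b$ is admissible for $\Phi$. So $(Gv,d',G*b)$ is a source for $\dot Jy_d$ as required.

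\medskip

Suppose now that $x,y\in K$ and $x\to y$. Let $(v,d,b)$ and $(v',d',b')$ be sources for $x$ and $y$ given by the claim. Let $l=e_{m-1}*h_2$. By part 1 of Theorem \ref{tframe}, every block admissible for $\Phi$ is linked to $l$. Let $g$ be a link from $b$ to $l$. By Corollary \ref{clink}, $|g*b|=t_{m-1}$ and
$$g(\hgt(v))\leq g(t_{m-1})<l(t_{m-1})\leq\hgt(u).$$
So $(gv,d,g*b)$ is a source for $gx$, and $\hgt(gv)<\hgt(u)$.

Since $\rk(y)<\rk(x)=\crit(g)$, we have $gy=y$ and hence $gx\to y$. If $a$ is admissible for $\Phi$ and $|a|<|b|$, then $a\lhd g*b$ by part 2 of Corollary \ref{clink}. This applies to $b'$ and to admissible blocks located at the points of $y$. Also $\hgt(v')\leq t_{m-1}=|g*b|$. By Lemma \ref{lrevise} there is a live play of height at most $\hgt(gv)$, contrary to the incompressibility of $u$.
\qed

\section{Interpreting $\ZF$}\label{sz}

Let $\T$ be the theory in the language of the structures $X_\Phi$, with an additional predicate $K$, whose axioms are:
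\begin{itemize}
\item[(T1)] all universal sentences without $K$ which hold in every $X_\Phi$;
\item[(T2)] $\forall x\exists y\,\big(K(y)\wedge K(\dot Jy)\wedge(y=x\vee x\to y)\big)$;
\item[(T3)] $\forall x\forall y\,\neg\big(K(x)\wedge K(y)\wedge x\to y\big)$.
\end{itemize}
In this section we argue in $\T$, and statements about formulas are schemes. The facts about ranks, pairs, claims and $\to$ which we use belong to (T1). In particular, for fixed $\varphi$, $k$ and $m$ the definition of $[\varphi;\vec d;\vec a]\to y$ is quantifier free, since the object $b$ in its first clause is $R(y)$.

Define $x\in s$ to mean that $\langle s,x\rangle$ is a claim and $K(\langle s,x\rangle)$. This implies $x\prec s$. Every symbol of $\cal L$ now has a meaning. Put
$$M_0=\{x:x\prec c_0\},\qquad M_1=\{x:x\prec\dot Jc_0\}.$$
The points $c_i$ are in $M_1$, and $\dot J$ is the identity on $M_0$.

\begin{lem}\label{ltruth}\
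\begin{enumerate}
\item $K(x)$ iff there is no $y$ with $K(y)$ and $x\to y$.
\item For $x$ in $M_1$, $K(x)$ iff $K(\dot Jx)$.
\item A claim $[\varphi;\vec d;\vec a]$ satisfies $K$ iff $\varphi(\vec a)$.
\end{enumerate}
\end{lem}
\pf
Given $x$, take $y$ from (T2). If $K(x)$, then (T3) gives one direction of part 1. It also forces $y=x$, so $K(\dot Jx)$. If $K(x)$ fails then $x\to y$, which gives the other direction. If in addition $x$ is in $M_1$, then $\dot Jx\to\dot Jy$, so $K(\dot Jx)$ fails by (T3).

Part 3 follows from part 1 by induction on $\varphi$, with one case for each clause in the definition of $\to$. For the third clause, note that $\langle0,d_0\rangle$ is not a claim and therefore satisfies $K$.
\qed

\begin{lem}\label{lelem}\
\begin{enumerate}
\item For bounded $\varphi$ and $\vec a$ in $M_1$, $\varphi(\vec a)$ iff $\varphi(\dot J\vec a)$.
\item $M_0$ is an elementary substructure of $M_1$ for the language $\cal L$.
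\item For bounded $\varphi$, $\vec a$ in $M_1$ and $b$ in $M_0$, there is $s$ in $M_0$ whose elements are exactly the $x\preceq b$ with $\varphi(\vec a,x)$.
\end{enumerate}
\end{lem}
\pf
For part 1 we may assume $\varphi$ is an $m$-formula, say of depth at most $k$. If there are $d_0\prec\cdots\prec d_k$ in $M_1$ above $\vec a$, the equivalence follows from Lemma \ref{ltruth}, because $\dot J[\varphi;\vec d;\vec a]=[\varphi;\dot J\vec d;\dot J\vec a]$. So it suffices to show that $M_1$ has no element of largest rank.

Let $\psi(v,x)$ be $\exists y\prec v\,(x\prec y)$. Both $\psi$ and $\forall x\prec v\,\psi$ have normal forms of depth at most 9. Using $c_1,\ldots,c_{10}$ for $\vec d$, we already have the equivalence for these two formulas and parameters $\preceq c_0$. For $x\prec c_0$, the point $c_0$ witnesses $\psi(\dot Jc_0,\dot Jx)$, so $\psi(c_0,x)$. Thus $\forall x\prec c_0\,\psi(c_0,x)$, and hence $\forall x\prec\dot Jc_0\,\psi(\dot Jc_0,x)$, as required.

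For part 2, apply part 1 to formulas relativized to $\prec c_0$.

For part 3, let $\chi(\vec a,b,x)$ be a normal form of $x\preceq b\wedge\varphi(\vec a,x)$. Choose a sufficiently long sequence $\vec d$ in $M_1$ above $\vec a$ and $b$, and let $s'=\langle\chi,\langle0,\vec d\,\rangle,\vec a,b\rangle$. By Lemma \ref{ltruth}, $s'$ has the required elements, and it lies in $M_1$. By part 1, every element of $\dot Js'$ is $\preceq b$, and for $x\preceq b$ we have $x\in s'$ iff $x\in\dot Js'$. So some object $\prec\dot Jc_0$, namely $s'$, has the same elements as $\dot Js'$. This is a bounded statement about $\dot Jc_0$ and $\dot Js'$. By part 1, some $s\prec c_0$ has the same elements as $s'$.
\qed

\begin{thm}\label{tzf}
$\T$ interprets $\ZF$. Moreover, $\T$ defines a map from the natural numbers of the interpretation to objects which preserves $0$, $1$, $+$ and $\cdot$.
\end{thm}
\pf
Work in the $\cal L$-structure $M_0$, and call a definable class {\it small} if it is bounded in $\preceq$. The following hold there.
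\begin{itemize}
\item[(a)] Every small class is the class of elements of an object.
\item[(b)] If $\forall x\preceq a\,\exists y\,\varphi$, then $\exists b\,\forall x\preceq a\,\exists y\preceq b\,\varphi$.
\item[(c)] For each $a$ there is $b$ such that every object whose elements are all $\preceq a$ has the same elements as some object $\preceq b$.
\end{itemize}
Statement (a) is part 3 of Lemma \ref{lelem}, applied to a formula relativized to $\prec c_0$. For parameters in $M_0$, the conclusions of (b) and (c) hold in $M_1$ with $b=c_0$, by parts 2 and 3 of that lemma respectively. By part 2 they hold in $M_0$.

It remains to arrange extensionality and foundation, which we do in the usual way (compare \cite{Fr73}). The pairs from a small class form a small class, so (a) allows us to quantify over small relations. A {\it bisimulation} is a relation such that, whenever $x$ is related to $y$, each element of $x$ is related to some element of $y$ and each element of $y$ has some element of $x$ related to it. Let $x\simeq y$ mean that some small bisimulation relates $x$ to $y$. Call $x$ {\it well-founded} if it belongs to no small class each of whose members has an element in the class.

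Each class $\{x:x\preceq a\}$ contains the elements of its members. So allowing arbitrary definable classes in these two definitions would change nothing. Hence $\simeq$ is an equivalence relation, and $x\simeq y$ iff each element of either is equivalent to an element of the other. Likewise, an object is well-founded iff all its elements are, and $\in$-induction holds on the well-founded objects.

Let $V$ consist of the well-founded objects modulo $\simeq$, where the class of $x$ is a member of the class of $y$ iff $x$ is equivalent to an element of $y$. Extensionality and foundation hold in $V$. By (a), every small class of well-founded objects represents a set of $V$. This gives the empty set, pairing, union and separation. Collection follows from (b), and power set from (c). For infinity, form $V$ in $M_1$ as well. There the well-founded objects $\prec c_0$ represent a set which contains $\emptyset$ and is closed under $x\mapsto x\cup\{x\}$. So infinity holds in the version of $V$ formed in $M_1$, and by elementarity in the version formed in $M_0$.

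By (a), induction on the natural numbers of $V$ holds for every property definable in $M_0$. We can therefore define a map $\iota$ on them by $\iota(0)=0$ and $\iota(k+1)=\iota(k)+1$, using small relations as approximations. The recursion equations for $+$ and $\cdot$ on numerals are in (T1), so induction shows that $\iota$ preserves these operations.
\qed

\section{Lengths of Proofs}\label{sl}

\begin{thm}\label{tsound}
Assume $Q$ exists. If $\ZFC$ has a proof of length at most $\tow(1500)$ that a given Turing machine halts, then the machine halts.
\end{thm}
\pf
Suppose that machine number $e$ has such a proof but does not halt. Then
$$\forall\vec x\ \big(p(e,\vec x)+0\neq q(e,\vec x)+0\big)$$
is an axiom of (T1). Relativizing the proof to $L$ gives a proof in $\ZF$ that $p(e,\vec x)=q(e,\vec x)$ has a solution. By Theorem \ref{tzf}, this yields a refutation of $\T$.

We estimate its length. Both relativization and interpretation translate a proof line by line, adding a derivation of the translation of each axiom used. These derivations are built by recursion on formulas. In Section \ref{sz}, passing to a normal form at most exponentiates the size of a formula, Lemma \ref{ltruth} takes a number of steps polynomial in the size of the normal form, and the remaining arguments substitute formulas into fixed derivations. So the whole transformation costs only a few exponentials. Allowing a hundred of them, which also absorbs the fixed derivations, the refutation has length at most $\tow(1600)$.

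Apply Herbrand's theorem, with (T1), (T3) and the equality axioms for $U$, and with the matrix of (T2) for $\theta$. We obtain $n\leq\tow(\tow(1601))$ and terms $\tau_0,\ldots,\tau_{n-1}$ such that $U\cup\{\theta(\tau_d,y_d):d<n\}$ is unsatisfiable. Since $3\cdot2^n\leq\Lambda-10$, there is an incompressible play $(\Phi,y_0,\ldots,y_{n-1})$ for these terms. Expand $X_\Phi$ by the set $K$ of Theorem \ref{tinc}. The expansion satisfies (T1) by definition, (T3) by that theorem, and each $\theta(\tau_d,y_d)$ by the definition of a play. This is a contradiction.
\qed

\medskip

\noindent{\bf Proof of the Main Theorem.}
Let $B$ be the machine which lists all proofs in $\ZFC$ of length at most $\tow(1500)$ and, whenever the conclusion is that a given machine halts, simulates that machine to completion. The bound is computed by $B$, so $B$ has a short description. The proof of Theorem \ref{tsound} is an ordinary argument in $\ZFC$. Formalized, it gives a proof of length less than $\tow(100)$ of the statement
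\begin{center}
if $Q$ exists then $B$ halts.
\end{center}

We prove part 1 with $\tow(1001)$ in place of $\tow(1000)$. Assume $\ZFC$ has a proof of that length that $P$ halts. By Theorem \ref{tsound}, $P$ does halt, say after $s$ steps. Let $P'$ be the following machine. It runs $P$, counts the number $s$ of steps, and computes $A_s$. If $\pi_s(1)\geq32$ it then runs $B$, and otherwise it stops.

If $P'$ runs $B$ then $Q$ exists. So the statement displayed above, together with the given proof for $P$, yields a proof of length less than $\tow(1500)$ that $P'$ halts. Hence the computation of $B$, which is finite, contains a complete simulation of $P'$. If $s\geq Q$, then $\pi_s(1)\geq32$ by (L4), and the computation of $P'$ properly contains that of $B$. This is impossible, so $s<Q$.

For part 2, consider the machine which computes $A_0,A_1,\ldots$ until the first row has period 32. It takes at least $Q$ steps. A proof of length at most $\tow(1000)$ that $Q$ exists would give a proof of length at most $\tow(1001)$ that this machine halts, contradicting what was just shown.
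\qed

\renewcommand{\refname}{\normalsize\centering REFERENCES}
\end{document}
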